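\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\BMO}{BMO}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Dimension-free local exponential decay: the John--Nirenberg\\ and reverse H\"older inequalities on cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The John--Nirenberg and John--Str\"omberg inequalities for cubes of $\mathbb R^n$ are shown to hold with constants independent of $n$, and the geometric question to which Cwikel, Sagher and Shvartsman reduced this problem is answered in the affirmative. We also remove the dimension from the reverse H\"older inequality for Muckenhoupt weights, from the openness of the $A_p$ condition and from Gehring's lemma. All these results follow from one reverse weak type estimate, which rests on a vector-valued overlap bound for the halos of stopping cubes.
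\end{abstract}

\setcounter{tocdepth}{1}
\renewcommand*\contentsname{Summary}
\tableofcontents

\section{Introduction and main results}

Recall that a real function $f$, integrable on a cube $Q\subset\mathbb R^n$, belongs to $\BMO(Q)$ if
\[
\|f\|_{\BMO(Q)}=\sup_{V\subseteq Q}\frac1{|V|}\int_V|f-\av f_V|<\infty,\qquad \av f_V=\frac1{|V|}\int_Vf .
\]
Here $V$ runs over cubes, and all cubes in this paper have sides parallel to the axes. F. John and L. Nirenberg \cite{JN} proved that such a function satisfies
\begin{equation}\label{eq:JN}
|\{x\in Q:|f(x)-\av f_Q|>t\}|\le C\exp\Big(-\frac{c\,t}{\|f\|_{\BMO(Q)}}\Big)|Q|,\qquad t>0.
\end{equation}
This is the model for the local exponential decay estimates that are now derived from sparse domination, see \cite{L,LN,CLPR}. The usual proofs stop at dyadic cubes. An average can grow by a factor $2^n$ from a cube to one of its children, so these proofs give $c$ of order $2^{-n}$. The same factor enters the reverse H\"older inequality for $A_p$ weights. Our purpose is to show that in both cases the dimension plays no role.

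\subsection{Local exponential decay estimates}

Whether $c$ and $C$ in \eqref{eq:JN} can be taken independent of $n$ is a well known open problem, discussed at length in \cite{CSS}. They can be if cubes are replaced by arbitrary rectangles, thanks to a rising sun lemma \cite{KLS,Ko}, or by heat or Poisson averages, as shown by L. Slavin and P. Zatitskii \cite{SZ}. I. Wik \cite{W} obtained absolute constants for ``false cubes'', which arise from halving one side at a time. By comparing the two norms he got \eqref{eq:JN} for true cubes with $c$ of order $n^{-1/2}$. This is the best order for cubes that we know of. The same order is obtained for balls in \cite{SZ}.

Our first result settles the problem for cubes.

\begin{thm}\label{Thm:JN}
There are absolute constants $c,C>0$ such that \eqref{eq:JN} holds for every $n\ge1$, every cube $Q\subset\mathbb R^n$ and every $f\in\BMO(Q)$.
\end{thm}

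F. John \cite{J} and J.-O. Str\"omberg \cite{St} showed that it is enough to control $f$ on most of each cube. We use the local oscillation of A. Lerner and F. Nazarov \cite{LN},
\[
\omega_\lambda(f;V)=\inf\Big\{\sup_Ef-\inf_Ef:\ E\subseteq V,\ |E|\ge(1-\lambda)|V|\Big\},
\]
and we write $m_f(Q)$ for a median of $f$ on $Q$. Theorem \ref{Thm:JN} is a consequence of the following statement.

\begin{thm}\label{Thm:JS}
There is an absolute constant $\lambda_0>0$ with the following property. Let $f$ be a real measurable function on a cube $Q\subset\mathbb R^n$, let $\beta>0$, and assume that $\omega_{\lambda_0}(f;V)\le\beta$ for all cubes $V\subseteq Q$. Then
\[
|\{x\in Q:|f(x)-m_f(Q)|>2k\beta\}|\le2^{-k}|Q|,\qquad k=0,1,2,\dots
\]
\end{thm}

\subsection{The question of Cwikel, Sagher and Shvartsman}

M. Cwikel, Y. Sagher and P. Shvartsman \cite{CSS} reduced the problem to a question about two sets, their Question A. They asked whether the statement below holds for some $\tau\in(0,\frac12)$. It holds for every $\tau$.

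\begin{thm}\label{Thm:CSS}
For each $\tau>0$ there is $s>0$, depending only on $\tau$, such that the following holds. If $E_+$ and $E_-$ are disjoint measurable subsets of a cube $Q\subset\mathbb R^n$ and
\[
\min\{|E_+|,|E_-|\}>\tau\,|Q\setminus(E_+\cup E_-)|,
\]
then some cube $V\subseteq Q$ satisfies $\min\{|E_+\cap V|,|E_-\cap V|\}\ge s|V|$.
\end{thm}

\subsection{Reverse H\"older inequalities}

A weight $w$ belongs to $A_p$, $1<p<\infty$, if $[w]_{A_p}=\sup_V\av w_V\av{w^{1-p'}}_V^{p-1}$ is finite. The higher integrability of these weights goes back to B. Muckenhoupt \cite{M} and to R. Coifman and C. Fefferman \cite{CF}. F. Gehring \cite{G} proved that reverse H\"older inequalities improve themselves. The sharp form in terms of the Fujii--Wilson constant \cite{HP,HPR} has the exponent $1+1/(\tau_n[w]_{A_\infty})$, with $\tau_n$ of order $2^n$. Exponents that do not depend on $n$ are known for rectangles \cite{Ki,LPR} and for semigroup averages \cite{SZ}. We are not aware of such a result for cubes.

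Our hypothesis is one of the classical forms of the $A_\infty$ condition.

\begin{thm}\label{Thm:RH}
For each $\gamma\in(0,1)$ there is $\varepsilon>0$, depending only on $\gamma$, such that the following holds. Let $w\ge0$ be integrable on a cube $Q\subset\mathbb R^n$, and assume that
\begin{equation}\label{eq:Ainf}
|\{x\in V:w(x)\ge\gamma\av w_V\}|\ge\gamma|V|\qquad\text{for all cubes }V\subseteq Q.
\end{equation}
Then $\av{w^{1+\varepsilon}}_Q\le2\av w_Q^{1+\varepsilon}$.
\end{thm}

\begin{cor}\label{Cor:Ap}
Let $1<p<\infty$ and $K\ge1$. There are $\varepsilon>0$ and $q\in(1,p)$, depending only on $p$ and $K$, such that every weight on $\mathbb R^n$ with $[w]_{A_p}\le K$ satisfies
\[
\av{w^{1+\varepsilon}}_Q\le2\av w_Q^{1+\varepsilon}\quad\text{for all cubes }Q,\qquad\text{and}\qquad[w]_{A_q}\le2^{p-1}K .
\]
\end{cor}

\begin{cor}\label{Cor:Gehring}
Let $1<q<\infty$ and $K\ge1$. There is $u>q$, depending only on $q$ and $K$, such that the following holds. If $w\ge0$ is integrable on a cube $Q\subset\mathbb R^n$ and $\av{w^q}_V^{1/q}\le K\av w_V$ for all cubes $V\subseteq Q$, then $\av{w^u}_Q^{1/u}\le2K\av w_Q$.
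\end{cor}

\begin{rem}
The constants have not been optimized. In a fixed dimension, our $\varepsilon$ depends on the weight in a much worse way than the exponent of \cite{HP}. The proofs use that cubes can be tiled by cubes, and they say nothing about balls.
\end{rem}

\subsection{A reverse weak type estimate}

Parts of our argument resemble the scheme by which M. E. Cejas, K. Li, C. P\'erez and I. P. Rivera-R\'{\i}os \cite{CLPR} treat local decay and the $C_p$ condition. There a family of stopping cubes is sorted according to the dyadic size of the averages. Following E. Sawyer \cite{S}, each class is then measured through a sum $\sum_jM(\chi_{Q_j})^q$, where $M$ is the Hardy--Littlewood maximal operator. This is the $q$-th power of the vector-valued maximal function of Fefferman and Stein \cite{FS}, applied to the characteristic functions of disjoint cubes.

The stopping cubes that cause the dependence on $n$ are those on which the average jumps by a large factor. We show that such cubes are surrounded by a large halo, and that the halos created in different generations overlap very little. The outcome is the next theorem, in which $\widehat U$ denotes the dyadic parent of $U$.

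\begin{thm}\label{Thm:Main}
Let $\gamma\in(0,1)$ and $\Lambda\ge16$. There are constants $C_\gamma$, depending only on $\gamma$, and $\eta=\eta(\gamma,\Lambda)>0$ such that the following holds in every dimension. Let $\U$ be a family of pairwise disjoint proper dyadic subcubes of a cube $Q$, and let
\[
h=\sum_{U\in\U}a_U\chi_U,\qquad 8\le a_U\le\Lambda .
\]
Let $G,N\subseteq Q$ be measurable. Assume that
\begin{enumerate}
\item[(i)] $\av h_{\widehat U}\le\eta$ for every $U\in\U$;
\item[(ii)] $|G\cap U|\ge\gamma|U|$ for every $U\in\U$;
\item[(iii)] $|N\cap V|\ge\gamma|V|$ for every cube $V\subseteq Q$ with $\av{h\chi_G}_V\ge\gamma^2/16$.
\end{enumerate}
Then
\[
\int_Qh\le C_\gamma\,(\log\log\Lambda)\,|N| .
\]
\end{thm}

The halo is defined by a martingale that reveals the coordinates one at a time, a randomized version of Wik's bisection. The main observation is that, at suitable times, this martingale is an average over true cubes: those obtained by cutting each side into an odd number of equal parts. These partitions are not nested. We deal with this by a last exit decomposition, a device from probabilistic potential theory \cite{Ch}. The overlap bound, Lemma \ref{Lem:Overlap}, takes the place of the Fefferman--Stein inequality.

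The paper is arranged as follows. Section \ref{sec:Prel} fixes the notation and introduces the martingale. Theorem \ref{Thm:Main} is proved in Section \ref{sec:Main}. Section \ref{sec:Decay} contains the proofs of Theorems \ref{Thm:JN}, \ref{Thm:JS} and \ref{Thm:CSS}, and Section \ref{sec:Weights} those of the weighted estimates. In the Appendix we derive two estimates on the discrete cube from classical inequalities.

\section{Preliminaries}\label{sec:Prel}

\subsection{Notation and basic definitions}

Null sets are ignored. We denote by $\mathcal D(Q)$ the family formed by $Q$ and its dyadic descendants, and we write $w(E)=\int_Ew$. For a cube $W$ and an odd integer $k$, the \emph{$k$-tiles} of $W$ are the $k^n$ congruent cubes into which $W$ can be divided.

For an integer $b\ge1$ let
\[
\mathcal T_b=\{m2^{-l}:\ m,l\in\mathbb N,\ 2^b\le m<2^{b+1},\ l\ge b+1\}\subset(0,1).
\]
These are the numbers with $b+1$ significant binary digits. For each $t\in(0,1)$ there is $r\in\mathcal T_b$ with $(1-2^{-b})t\le r\le t$.

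\begin{defn}
The \emph{cut points} of an interval $I$ with center $c_I$ are $c_I$ and the points $c_I\pm r|I|/2$ with $r\in\mathcal T_b$. A function on a cube $W=I_1\times\dots\times I_n$ is \emph{$b$-adapted} if it depends on each coordinate $x_i$ only through the position of $x_i$ relative to the cut points of $I_i$.
\end{defn}

\subsection{The face martingale}\label{subsec:Face}

Fix a cube $W$ and identify it with $[-1,1]^n$ by a translation and a dilation. Let $\Pb$ be the normalized Lebesgue measure on $W$ and $\E$ the corresponding mean. Let $g\ge0$ be constant on each dyadic child of $W$, so that $g$ is a function of the signs $\sigma_i=\operatorname{sgn}x_i$.

For $0<r\le1$ put
\[
S_r(x)=\{i:|x_i|<r\}.
\]
Let $g_r(x)$ be the mean of $g$ over all choices of the signs $\sigma_i$ with $i\in S_r(x)$, the other signs being those of $x$. Let $\G_r$ be the $\sigma$-algebra generated by the variables $x_i\chi_{\{|x_i|\ge r\}}$, $1\le i\le n$. It increases as $r$ decreases. We shall use three elementary facts.

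\begin{enumerate}
\item[(F1)] Given $\G_r$, the coordinates $x_i$ with $i\in S_r$ are independent and uniform on $(-r,r)$. Hence $g_r=\E[g\,|\,\G_r]$. As $r$ decreases, this is a martingale that starts at $g_1=\E g$ and equals $g$ once $r\le\min_i|x_i|$. In particular $\Pb(\sup_rg_r\ge t)\le\E g/t$ for $t>0$.

\item[(F2)] As $r$ decreases, the indices leave $S_r$ one at a time, at the moments $r=|x_i|$. The value $g_r$ changes only at these moments, and each change at most doubles it. The description of the conditional law in (F1) remains true at a stopping time which is one of these moments.

\item[(F3)] Let $k$ be odd and let $V$ be a $k$-tile. Each side of $V$ is either the interval $(-1/k,1/k)$ or lies outside it, on one side of the origin. So $S_{1/k}$ and the signs $\sigma_i$ with $i\notin S_{1/k}$ are constant on $V$. Suppose that a function $\psi$ depends only on these data and on the coordinates $x_i$ with $i\in S_{1/k}$. Then
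\[
\E[\psi\,|\,\G_{1/k}]=\av\psi_V\qquad\text{on }V .
\]
This applies to $g$ and to any function of $g$ and of the variables $g_r$ with $r\le1/k$. In particular $g_{1/k}=\av g_V$ on $V$.
\end{enumerate}

\begin{defn}
The \emph{halo} of $g$ is the set
\[
Z_b(g)=\{x\in W:\ g_r(x)\ge\tfrac12\text{ for some }r\in\mathcal T_b\}.
\]
\end{defn}

The characteristic function of the halo is $b$-adapted, and $\Pb(Z_b(g))\le2\,\E g$ by (F1).

\subsection{Two estimates on the discrete cube}

The first lemma says that the martingale changes little when a small proportion of the remaining signs is revealed. The second says that it stays small for a long time if it starts very low. Both are proved in the Appendix.

\begin{lem}\label{Lem:Ent}
Let $S$ be a finite set, and let $v:\{-1,1\}^S\to[0,\Lambda]$ have mean $a\ge1$. Let $T$ be a random subset of $S$, independent of the signs, that contains each element independently with the same probability $p\le\delta$. Let $v_T$ be the mean of $v$ over the signs outside $T$. Then
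\[
\E|v_T-a|\le a\sqrt{2\delta\log\Lambda}.
\]
\end{lem}

\begin{lem}\label{Lem:Hyp}
Let $g$ be as in Section \ref{subsec:Face}, with $g\le\Lambda$ and $\E g\le1\le\Lambda$. Then
\[
\E g_r^2\le\Lambda\,(\E g)^{1+r/2},\qquad0<r<1.
\]
\end{lem}

\section{Proof of the reverse weak type estimate}\label{sec:Main}

Fix $\gamma\in(0,1)$ and $\Lambda\ge16$. Let $b$ be the least integer such that $\delta=2^{-b}$ satisfies $\delta\le\gamma^2/(512\log\Lambda)$, and let $\eta=(\gamma/(4\Lambda))^{4/\delta}<1$. Then
\begin{equation}\label{eq:param}
2\sqrt{2\delta\log\Lambda}\le\frac\gamma8,\qquad\frac12\Lambda\eta^{\delta/4}=\frac\gamma8,\qquad b\le C_\gamma\log\log\Lambda .
\end{equation}

\subsection{Lemmata}

We begin with a single generation of stopping cubes. The next lemma shows that $N$ occupies a fixed part of the halo.

\begin{lem}\label{Lem:Halo}
Let $g$ be constant on each child of a cube $W$, with values in $\{0\}\cup[8,\Lambda]$, and assume that $0<\mu:=\E g\le\eta$. Let $G,N\subseteq W$ be measurable sets such that $\E[g\chi_G]\ge\gamma\mu$, and such that $|N\cap V|\ge\gamma|V|$ for every tile $V$ with $\av{g\chi_G}_V\ge\gamma^2/16$. Then
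\[
\Pb\big(N\cap Z_b(g)\big)\ge2^{-20}\gamma^6\mu .
\]
\end{lem}

\begin{proof}
The letters $k,k'$ denote odd positive integers. Let $L$ be the largest $k$ such that $g_{1/k}\in[1,8)$, and put $L=0$ if there is none. This makes sense, because $g_{1/k}=g\notin[1,8)$ for large $k$.

\medskip
\emph{Step 1. We claim that}
\begin{equation}\label{eq:visit}
\E[g\chi_{\{L=0\}}]\le\frac\gamma4\,\mu .
\end{equation}
Let $\rho$ be the first moment, as $r$ decreases, at which $g_r\ge2$. Put $\rho=0$ if this never happens. We have $\rho>0$ wherever $g\ne0$. On $\{\rho>0\}$ we have $2\le g_\rho<4$, by (F2) and because $g_1<2$.

On $\{\rho>\delta/2\}$ we have $g_\rho=\E[g_{\delta/2}\,|\,\G_\rho]$. Hence Lemma \ref{Lem:Hyp} and \eqref{eq:param} give
\[
\E[g\chi_{\{\rho>\delta/2\}}]=\E[g_\rho\chi_{\{\rho>\delta/2\}}]\le\frac12\E[g_\rho^2\chi_{\{\rho>\delta/2\}}]\le\frac12\E g_{\delta/2}^2\le\frac\gamma8\,\mu .
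\]

Now condition on $\G_\rho$ and assume that $0<\rho\le\delta/2$. Let $k$ be the least odd integer with $1/k\le\rho$. Then $k\rho<1+2\rho\le1+\delta$. Each index of $S_\rho$ has left $S_{1/k}$ with probability $1-1/(k\rho)\le\delta$, independently of the other indices and of the signs. So Lemma \ref{Lem:Ent} applies with $a=g_\rho$ and $v_T=g_{1/k}$. If $g_{1/k}\notin[1,8)$, then $g_{1/k}\le2|g_{1/k}-g_\rho|$, since $2\le g_\rho<4$. Therefore
\[
\E[g\chi_{\{L=0\}}\,|\,\G_\rho]\le\E[g_{1/k}\chi_{\{g_{1/k}\notin[1,8)\}}\,|\,\G_\rho]\le2g_\rho\sqrt{2\delta\log\Lambda}\le\frac\gamma8\,g_\rho .
\]
Since $\E[g_\rho\chi_{\{\rho>0\}}]=\mu$, this proves \eqref{eq:visit}.

\medskip
\emph{Step 2. The last exit decomposition.} Define
\[
\varphi_k=\E[g\chi_{\{L=k\}}\,|\,\G_{1/k}],\qquad\varphi=\sum_k\varphi_k .
\]
The event $\{L=k\}$ is determined by the variables $g_{1/k'}$ with $k'\ge k$. By (F3), $\varphi_k$ is therefore constant on each $k$-tile $V$. We denote this constant by $\varphi_k(V)$. It vanishes unless $1\le\av g_V<8$.

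Clearly $\E\varphi\le\mu$. Moreover
\[
\E\Big[\sum_{k'\ge k}\varphi_{k'}\,\Big|\,\G_{1/k}\Big]=\E[g\chi_{\{L\ge k\}}\,|\,\G_{1/k}]\le g_{1/k},
\]
and $g_{1/k}<8$ on the support of $\varphi_k$. Hence
\begin{equation}\label{eq:second}
\E\varphi^2\le2\sum_k\E[\varphi_k\,g_{1/k}]\le16\mu .
\end{equation}

Next we show that $\varphi$ is not small on most of the mass of $g$. The partial sum $\Phi_k=\sum_{k'\le k}\varphi_{k'}$ is $\G_{1/k}$-measurable, so
\[
\E[g\chi_{\{L\ge1,\ \varphi\le\gamma/4\}}]\le\sum_k\E[g\chi_{\{L=k\}}\chi_{\{\Phi_k\le\gamma/4\}}]=\E\sum_k\varphi_k\chi_{\{\Phi_k\le\gamma/4\}} .
\]
The last sum is at most $\gamma/4$ at every point, and it vanishes unless $\sup_rg_r\ge1$. By (F1), its mean is at most $\gamma\mu/4$. Together with \eqref{eq:visit}, this gives $\E[g\chi_{\{\varphi\le\gamma/4\}}]\le\gamma\mu/2$. Since $\E[g\chi_G]\ge\gamma\mu$, we obtain
\begin{equation}\label{eq:lower}
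\sum_k\ \sum_{V\ k\text{-tile}}\varphi_k(V)\av{g\chi_G}_V\,\Pb(V)=\E[\varphi\,g\chi_G]\ge\frac\gamma4\cdot\frac\gamma2\,\mu=\frac{\gamma^2}8\mu .
\end{equation}

\medskip
\emph{Step 3. Good tiles.} Call a $k$-tile $V$ good if $\varphi_k(V)>0$ and $\av{g\chi_G}_V\ge\gamma^2/16$. As $\E\varphi\le\mu$, the remaining tiles contribute at most $\gamma^2\mu/16$ to \eqref{eq:lower}. A good tile has $\av{g\chi_G}_V<8$. Thus
\begin{equation}\label{eq:good}
\sum_k\ \sum_{V\text{ good }k\text{-tile}}\varphi_k(V)\,\Pb(V)\ge2^{-7}\gamma^2\mu .
\end{equation}

Let $V$ be a good $k$-tile and write $Z=Z_b(g)$. Since $\av g_V\ge1>\mu$, we have $k>1$. Choose $r\in\mathcal T_b$ with $(1-\delta)/k\le r\le1/k$. For $x$ uniform in $V$, each index of $S_{1/k}$ has left $S_r$ with probability $1-kr\le\delta$. On $V\setminus Z$ we have $g_r<\frac12\le\frac12\av g_V$. Lemma \ref{Lem:Ent}, Chebyshev's inequality and \eqref{eq:param} give
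\[
|V\setminus Z|\le2\sqrt{2\delta\log\Lambda}\,|V|\le\frac\gamma8|V| .
\]
By hypothesis $|N\cap V|\ge\gamma|V|$, so $|N\cap Z\cap V|\ge\gamma|V|/2$. Now \eqref{eq:good}, the Cauchy--Schwarz inequality and \eqref{eq:second} yield
\[
2^{-8}\gamma^3\mu\le\E[\varphi\chi_{N\cap Z}]\le(16\mu)^{1/2}\,\Pb(N\cap Z)^{1/2},
\]
which is the desired estimate.
\end{proof}

The second lemma controls the overlap between different generations.

\begin{lem}\label{Lem:Overlap}
For each $W$ in a finite subfamily of $\mathcal D(Q)$, let $F_W\in L^2$ be supported in $W$, $b$-adapted on $W$ and of mean zero. Then
\[
\Big\|\sum_WF_W\Big\|_{L^2}^2\le(b+5)\sum_W\|F_W\|_{L^2}^2 .
\]
\end{lem}

\begin{proof}
We may assume that $Q=[0,1)^n$. We start with a fact in one dimension.

\emph{Claim. Let $J$ be a dyadic interval. At most $b+5$ dyadic intervals $I\supseteq J$ have a cut point in the interior of $J$.}

Let $I$ be such an interval and let $z$ be the cut point. If $z\ne c_I$, then $z=c_I\pm mu$, where $m<2^{b+1}$ and $u=2^{-l-1}|I|$. The number $u$ is a power of two, and $z$ is an integer multiple of it. An interior point of $J$ is not an integer multiple of $|J|$, so $u<|J|$. In all cases, then,
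\[
\operatorname{dist}(c_I,J)<2^{b+1}|J| .
\]
There are at most $b+4$ dyadic intervals $I\supseteq J$ with $|I|\le2^{b+3}|J|$. The larger ones have distinct centers, all multiples of $2^{b+3}|J|$. At most one such multiple lies within $2^{b+1}|J|$ of $J$. This proves the claim.

For $P\in\mathcal D(Q)$ let
\[
\Delta_PF=\sum_{P'\text{ child of }P}(\av F_{P'}-\av F_P)\chi_{P'}
\]
be the usual martingale difference. Since $F_W$ has mean zero and is supported in $W$, we have $\Delta_PF_W=0$ unless $P\subseteq W$. By orthogonality,
\begin{equation}\label{eq:mart}
\Big\|\sum_WF_W\Big\|_{L^2}^2=\sum_P\Big\|\sum_{W\supseteq P}\Delta_PF_W\Big\|_{L^2}^2 .
\end{equation}

Fix $P$. For $W\supseteq P$, let $S(W)$ be the set of indices $i$ such that the interior of the $i$-th side of $P$ contains a cut point of the $i$-th side of $W$. On $P$, the function $F_W$ depends only on the coordinates in $S(W)$. Identify the children of $P$ with $\{-1,1\}^n$ and expand $\Delta_PF_W$ in the Walsh functions $\prod_{i\in T}\sigma_i$. Only nonempty sets $T\subseteq S(W)$ occur.

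By the claim, each index $i$ belongs to $S(W)$ for at most $b+5$ cubes $W$. So each Walsh function occurs in at most $b+5$ of the expansions. Applying the Cauchy--Schwarz inequality to each Walsh coefficient, we get
\[
\Big\|\sum_{W\supseteq P}\Delta_PF_W\Big\|_{L^2}^2\le(b+5)\sum_{W\supseteq P}\|\Delta_PF_W\|_{L^2}^2 .
\]
Summing over $P$ and using \eqref{eq:mart} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Main}}

The hypotheses pass to subfamilies of $\U$, so we may assume that $\U$ is finite and nonempty. In what follows $W$ and $W'$ run over the parents of the cubes of $\U$. Put
\[
h_W=\sum_{U\in\U,\ \widehat U=W}a_U\chi_U,\qquad Z_W=Z_b(h_W)\subseteq W,\qquad F=\sum_W\chi_{Z_W}.
\]
Then $h=\sum_Wh_W$ and $|Z_W|\le2\int h_W$.

Since $h_W\le h$, conditions (i), (ii) and (iii) show that Lemma \ref{Lem:Halo} applies to $g=h_W$ and the sets $G\cap W$ and $N\cap W$. Adding over $W$,
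\begin{equation}\label{eq:NF}
\int_NF\ge2^{-20}\gamma^6\int_Qh .
\end{equation}

To estimate the $L^2$ norm of $F$, write $F=F_1+F_2$ with
\[
F_1=\sum_W\big(\chi_{Z_W}-\av{\chi_{Z_W}}_W\chi_W\big),\qquad F_2=\sum_W\av{\chi_{Z_W}}_W\chi_W .
\]
By Lemma \ref{Lem:Overlap},
\[
\|F_1\|_{L^2}^2\le(b+5)\sum_W|Z_W|\le2(b+5)\int_Qh .
\]
For the other term we have $0\le F_2\le2\sum_W\av{h_W}_W\chi_W$. By (i), $\sum_{W'\subseteq W}\int h_{W'}\le\int_Wh\le\eta|W|$. Expanding the square,
\[
\|F_2\|_{L^2}^2\le8\sum_W\av{h_W}_W\sum_{W'\subseteq W}\int h_{W'}\le8\eta\int_Qh .
\]
Consequently $\|F\|_{L^2}^2\le4(b+9)\int_Qh$. Combining this with \eqref{eq:NF} and the Cauchy--Schwarz inequality, we find
\[
\int_Qh\le2^{42}\gamma^{-12}(b+9)\,|N| .
\]
The bound for $b$ in \eqref{eq:param} finishes the proof. \qed

\section{Proofs of the local decay estimates}\label{sec:Decay}

\subsection{Proof of Theorem \ref{Thm:CSS}}

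Let $\gamma=\min\{\tau,1\}/4$. Choose $\Lambda\ge16$ so large that $C_\gamma\log\log\Lambda\le\gamma\Lambda$. Take $\eta=\eta(\gamma,\Lambda)$ from Theorem \ref{Thm:Main} and put
\[
s=\min\Big\{\frac{\gamma\eta}\Lambda,\ \frac{\gamma^2}{16\Lambda}\Big\}.
\]
Write $E_0=Q\setminus(E_+\cup E_-)$. Suppose that in no cube $V\subseteq Q$ do both $E_+$ and $E_-$ have density at least $s$. By symmetry we may assume that $|E_+|<s|Q|$. We shall prove that $|E_+|\le\tau|E_0|$, contrary to the hypothesis.

Consider the maximal cubes $U\in\mathcal D(Q)$ with $|E_+\cap U|\ge s|U|$. They are proper subcubes of $Q$, they cover $E_+$, and each of them satisfies $|E_-\cap U|<s|U|$. Let $\U$ consist of those with $|E_+\cap U|\ge\gamma|U|$, and let $\U'$ consist of the others.

If $U\in\U'$, then $|E_0\cap U|\ge(1-\gamma-s)|U|\ge|U|/2$. Hence
\begin{equation}\label{eq:small}
\sum_{U\in\U'}|E_+\cap U|\le2\gamma|E_0| .
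\end{equation}

Let $A$ be the union of the cubes of $\U$. We apply Theorem \ref{Thm:Main} with
\[
h=\Lambda\chi_A,\qquad G=E_+,\qquad N=E_+\cup E_0 .
\]
If $U\in\U$, every cube of $\U$ that meets $\widehat U$ is contained in it. So, by maximality,
\[
|A\cap\widehat U|\le\gamma^{-1}|E_+\cap\widehat U|<\gamma^{-1}s|\widehat U|,
\]
and (i) holds. Condition (ii) is the definition of $\U$. If $\av{h\chi_G}_V\ge\gamma^2/16$, then $E_+$ has density at least $s$ in $V$. Hence $E_-$ has density less than $s$ there, and (iii) holds too. The conclusion is $\Lambda|A|\le C_\gamma(\log\log\Lambda)|N|$, so that $|A|\le\gamma|N|$.

Together with \eqref{eq:small}, this gives
\[
|E_+|\le2\gamma|E_0|+\gamma(|E_+|+|E_0|).
\]
As $\gamma\le\frac14$, it follows that $|E_+|\le4\gamma|E_0|\le\tau|E_0|$. \qed

\subsection{Proofs of Theorems \ref{Thm:JS} and \ref{Thm:JN}}

\begin{proof}[Proof of Theorem \ref{Thm:JS}]
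Let $s$ be the constant of Theorem \ref{Thm:CSS} for $\tau=1$, and put $\lambda_0=s/2$. For $t\ge m_f(Q)$ consider
\[
E_+=\{x\in Q:f(x)>t+2\beta\},\qquad E_-=\{x\in Q:f(x)\le t\}.
\]
Each cube $V\subseteq Q$ contains a set of measure at least $(1-\lambda_0)|V|$ on which the oscillation of $f$ is less than $2\beta$. This set misses $E_+$ or $E_-$, so one of the two has density at most $\lambda_0<s$ in $V$.

Since $|E_+|\le|Q|/2\le|E_-|$, Theorem \ref{Thm:CSS} gives $|E_+|\le|Q\setminus(E_+\cup E_-)|$. In other words,
\[
|\{x\in Q:f>t+2\beta\}|\le\frac12|\{x\in Q:f>t\}| .
\]
By iteration, $|\{x\in Q:f>m_f(Q)+2k\beta\}|\le2^{-k-1}|Q|$. The same argument applies to $-f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:JN}]
We may assume that $\|f\|_{\BMO(Q)}=1$. Chebyshev's inequality gives $\omega_{\lambda_0}(f;V)\le2/\lambda_0$ for all cubes $V\subseteq Q$, and also $|m_f(Q)-\av f_Q|\le2$. By Theorem \ref{Thm:JS},
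\[
|\{x\in Q:|f-\av f_Q|>2+4k/\lambda_0\}|\le2^{-k}|Q|,\qquad k=0,1,2,\dots
\]
This is \eqref{eq:JN} with absolute constants.
\end{proof}

\section{Proofs of the weighted estimates}\label{sec:Weights}

\subsection{A technical lemma}

The classical proofs \cite{CF,G} pass through the following inequality, with a constant that contains the factor $2^n$. All level sets in this section are taken inside $Q$.

\begin{lem}\label{Lem:Cheb}
Assume \eqref{eq:Ainf}. There is $B\ge1$, depending only on $\gamma$, such that
\[
w(\{w>\lambda\})\le B\lambda\,|\{w\ge\gamma\lambda\}|\qquad\text{whenever }\lambda\ge\av w_Q>0 .
\]
\end{lem}

\begin{proof}
Let $\mathcal S$ be the family of maximal cubes $U\in\mathcal D(Q)$ with $\av w_U>\lambda$. They are proper subcubes of $Q$ and they cover $\{w>\lambda\}$. As in \cite{CLPR}, we sort them by the size of the averages:
\[
\mathcal S_j=\{U\in\mathcal S:\ 2^j\lambda<\av w_U\le2^{j+1}\lambda\},\qquad\Omega_j=\bigcup_{U\in\mathcal S_j}U,\qquad j\ge0 .
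\]

Put $\kappa=\gamma^4/16$, and choose an integer $m\ge1$ such that
\begin{equation}\label{eq:m}
\frac{2C_\gamma\log(m+3)}{\kappa\,m}\le\frac12 .
\end{equation}
Let $\Lambda=2^{m+3}$ and $\eta=\eta(\gamma,\Lambda)$. Choose an integer $i_0$ such that $2^{-i_0}\le\eta$ and $\kappa2^{i_0}>1$. All these numbers depend only on $\gamma$.

Fix $i\ge i_0$ and let $t=2^i\lambda$. We apply Theorem \ref{Thm:Main} with
\[
\U=\bigcup_{j=i+3}^{i+m+2}\mathcal S_j,\qquad a_U=\frac{\av w_U}t,\qquad G=\bigcup_{U\in\U}\{x\in U:w\ge\gamma\av w_U\},\qquad N=\{w\ge\kappa t\}.
\]
We have $8\le a_U\le\Lambda$. By maximality, $\av h_{\widehat U}\le\av w_{\widehat U}/t\le2^{-i}\le\eta$, which is (i). Condition (ii) follows from \eqref{eq:Ainf}. To check (iii), note that $w\ge\gamma t\,h\chi_G$. So $\av{h\chi_G}_V\ge\gamma^2/16$ implies $\gamma\av w_V\ge\kappa t$, and then \eqref{eq:Ainf} gives $|N\cap V|\ge\gamma|V|$. We conclude that
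\[
\sum_{j=i+3}^{i+m+2}w(\Omega_j)=t\int_Qh\le C_\gamma\log(m+3)\,2^i\lambda\,|\{w\ge\kappa2^i\lambda\}| .
\]

Now we add over $i\ge i_0$. On the left, each $j\ge j_0:=i_0+m+2$ appears $m$ times. On the right we use
\[
\sum_{i\ge i_0}2^i\lambda\,\chi_{\{w\ge\kappa2^i\lambda\}}\le\frac2\kappa\,w\chi_{\{w>\lambda\}} .
\]
In view of \eqref{eq:m}, the large jumps carry at most half of the mass:
\[
\sum_{j\ge j_0}w(\Omega_j)\le\frac12\,w(\{w>\lambda\}).
\]
Since $w(\{w>\lambda\})\le\sum_{j\ge0}w(\Omega_j)<\infty$, it follows that
\[
w(\{w>\lambda\})\le2\sum_{j<j_0}w(\Omega_j)\le2^{j_0+1}\lambda\sum_{U\in\mathcal S}|U|\le\frac{2^{j_0+1}}\gamma\,\lambda\,|\{w\ge\gamma\lambda\}| .
\]
In the last step we applied \eqref{eq:Ainf} to each $U\in\mathcal S$.
\end{proof}

\subsection{Proofs of Theorem \ref{Thm:RH} and its corollaries}

\begin{proof}[Proof of Theorem \ref{Thm:RH}]
The rest of the argument is standard. We may assume that $|Q|=\av w_Q=1$. Let $\varepsilon=\gamma^2/(2B)$. For $R>1$ put $I_R=\int_Qw\min\{w,R\}^\varepsilon$, which is finite. By Lemma \ref{Lem:Cheb},
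\begin{align*}
I_R&\le1+\varepsilon\int_1^R\lambda^{\varepsilon-1}w(\{w>\lambda\})\,d\lambda\le1+\varepsilon B\int_1^R\lambda^\varepsilon|\{w\ge\gamma\lambda\}|\,d\lambda\\
&\le1+\varepsilon B\int_Q\min\{w/\gamma,R\}^{1+\varepsilon}\le1+\frac{\varepsilon B}{\gamma^2}I_R .
\end{align*}
Hence $I_R\le2$, and we let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Ap}]
Let $\sigma=w^{1-p'}$. By Chebyshev's inequality,
\[
|\{x\in V:w<\gamma\av w_V\}|\le(\gamma\av w_V)^{p'-1}\sigma(V)\le(\gamma K)^{p'-1}|V| .
\]
So \eqref{eq:Ainf} holds with $\gamma$ depending only on $p$ and $K$, and the first assertion follows from Theorem \ref{Thm:RH}.

Since $[\sigma]_{A_{p'}}\le K^{p'-1}$, we also have $\av{\sigma^{1+\varepsilon'}}_V\le2\av\sigma_V^{1+\varepsilon'}$ for some $\varepsilon'=\varepsilon'(p,K)>0$. Define $q$ by $q-1=(p-1)/(1+\varepsilon')$. Then $w^{1-q'}=\sigma^{1+\varepsilon'}$, and so $[w]_{A_q}\le2^{q-1}[w]_{A_p}$.
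\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Gehring}]
Let $v=w^q$ and $\gamma=(2K)^{-\max\{q,q'\}}$. Let $V\subseteq Q$ be a cube with $\av v_V>0$, and let $\theta$ be the density in $V$ of the set $\{v\ge\gamma\av v_V\}$. By H\"older's inequality,
\[
K^{-1}\av v_V^{1/q}\le\av w_V\le\big(\gamma^{1/q}+\theta^{1/q'}\big)\av v_V^{1/q}.
\]
Thus $\theta\ge(2K)^{-q'}\ge\gamma$, and $v$ satisfies \eqref{eq:Ainf}. Theorem \ref{Thm:RH}, applied to $v$, gives the result with $u=q(1+\varepsilon)$.
\end{proof}

\appendix
\section{Quantitative estimates on the discrete cube}

The two lemmas proved here are direct consequences of known inequalities, which we state as they are needed.

\begin{proof}[Proof of Lemma \ref{Lem:Ent}]
For a probability density $\nu$ with respect to the uniform measure on a discrete cube, let $D(\nu)$ be the mean of $\nu\log\nu$. Take $\nu=v/a$. Then $D(\nu)\le\log\Lambda$, because $\nu\le\Lambda$. The marginal density of the signs in $T$ is $\nu_T=v_T/a$.

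Shearer's inequality \cite{CGFS} states the following for a random vector $\sigma=(\sigma_i)_{i\in S}$ with Shannon entropy $H(\sigma)$. If a random set $T$ contains each index with probability $p$, then $\E_TH(\sigma_T)\ge pH(\sigma)$. Let $\sigma$ have density $\nu$. Since $D(\nu_T)=|T|\log2-H(\sigma_T)$ and $\E_T|T|=p|S|$, we get
\[
\E_TD(\nu_T)\le pD(\nu)\le\delta\log\Lambda .
\]
Pinsker's inequality states that $\|\nu_T-1\|_{L^1}\le\sqrt{2D(\nu_T)}$. We average over $T$ and use the concavity of the square root.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem:Hyp}]
Let $\widehat g(T)$, $T\subseteq\{1,\dots,n\}$, be the Walsh coefficients of $g$. Averaging over the signs in $S_r$ keeps exactly the terms with $T\cap S_r=\emptyset$. The set $S_r$ is independent of the signs and contains each index independently with probability $r$. Hence
\[
\E g_r^2=\sum_T(1-r)^{|T|}\,\widehat g(T)^2 .
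\]
Bonami's hypercontractive inequality \cite{B} states that $\sum_T\theta^{|T|}\widehat g(T)^2\le\|g\|_{L^{1+\theta}}^2$ for $0\le\theta\le1$. With $\theta=1-r$,
\[
\E g_r^2\le\big(\Lambda^{1-r}\,\E g\big)^{2/(2-r)}\le\Lambda\,(\E g)^{1+r/2}.\qedhere
\]
\end{proof}

\end{document}
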